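# The Markov uniqueness conjecture holds for almost all Markov numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Frobenius's uniqueness conjecture says that a Markov triple is determined by its largest entry. There are about $0.18(\log X)^2$ Markov triples with largest entry at most $X$. We prove that the conjecture holds for all but $O((\log\log X)^{28})$ of them. This gives an unconditional asymptotic formula for the number of distinct Markov numbers. The proof rests on the McShane–Rivin norm and the exponential decay of the corners of its unit ball.

## 1. Introduction

A *Markov triple* is a solution of $a^2+b^2+c^2=3abc$ in integers $1\le a\le b\le c$. Let $r(n)$ be the number of Markov triples with $c=n$. The *Markov numbers* are the $n$ with $r(n)\ge1$. The uniqueness conjecture, which goes back to Frobenius [F] in 1913, says that $r(n)\le 1$. See [A] for its history.

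**Previous results.**

- Uniqueness is known under arithmetic hypotheses, for example when $n$ is a prime power or twice one, or when $3n-2$ or $3n+2$ is prime (Baragar [Ba], Button [Bu], Schmutz [S], Zhang [Zh]).
- Tan and Zhang [TZ] report a computer verification for $n\le10^{500000}$.
- Zagier [Za] counted Markov numbers *with multiplicity*. With the error term of McShane and Rivin [MR1, MR2], the count is
$$\sum_{n\le X}r(n)=C_0(\log X)^2+O(\log X\log\log X),\qquad C_0=0.1807\ldots \tag{1}$$
See [R] for recent work on counting triples.
- The best general bound is $r(n)\ll(\log\log n)^2$, due to Doan, Li and Nguyen [DLN]; see the account in [GMS, §1]. With (1), it gives $\gg(\log X/\log\log X)^2$ distinct Markov numbers up to $X$.

I know of no earlier proof that a positive proportion of Markov numbers are unique, or that the number of distinct Markov numbers up to $X$ has order $(\log X)^2$.

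**Theorem.** *For $X\ge 16$,*
$$\sum_{n\le X}r(n)\bigl(r(n)-1\bigr)\ll(\log\log X)^{28}.$$

**Corollary.**

1. *Only $O((\log\log X)^{28})$ Markov numbers up to $X$ violate uniqueness. In particular, the conjecture holds for a set of Markov numbers of relative density one.*
2. *The number of distinct Markov numbers up to $X$ is $C_0(\log X)^2+O(\log X\log\log X)$.*

Both parts follow from the Theorem and (1), since $r-1\le r(r-1)$ for $r\geq 1$. The Theorem does not show that the exceptional set is finite, and the full conjecture remains open. I have not optimized the exponent $28$.

**Method.** McShane and Rivin showed that the lengths of simple closed geodesics on a punctured torus extend to a norm $\ell$ on $\mathbb R^2$. Its unit ball has an exponentially small corner at each rational direction and is flat elsewhere. They used the norm to count lattice points in $\{\ell\le L\}$. We count lattice points on the cone $\ell(x)=\ell(y)$ in $\mathbb R^4$.

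Section 3 shows that few such points can approach a fixed pair of directions at matching rates. Section 4 combines this with flatness and a determinant argument, in the spirit of Bombieri and Pila [BP], to place all the points in few planes. Section 5 bounds the number of points in one plane: many points would force corners of the two norms to cancel, and this can happen only rarely. The geometry of the norm ball is also the basis of [DLN].

## 2. The norm

### Notation and quoted results

Let $P$ be the set of primitive vectors in $\mathbb Z_{\ge0}^2$. Put $|x|=|x_1|+|x_2|$ and $\langle x,y\rangle=|\det(x,y)|$. Let $P_N=\{x\in P:|x|\le N\}$.

For non-parallel $a,b$ in the quadrant, the *interval* $(a,b)$ is the cone $\{\alpha a+\beta b:\alpha,\beta>0\}$. Closed and half-open intervals are defined likewise, and no orientation is implied. Vectors of $\mathbb R^2\times\mathbb R^2$ are written $(x;y)$.

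**The Stern–Brocot tree.** Vectors $u,v\in P$ form a *Farey pair* if $\langle u,v\rangle=1$, and then $[u,v]$ is a *Farey interval*. These intervals arise from $[e_1,e_2]$ by repeatedly splitting $[u,v]$ at $u+v$. The vectors $u,v$ are the *parents* of $u+v$.

Each open interval $(a,b)$ contains a unique shortest vector $s=\operatorname{sh}(a,b)$ of $P$, and lies between the parents of $s$. So every other $z\in P\cap(a,b)$ has the form
$$z=\alpha s+\beta p,\qquad \alpha,\beta\in\mathbb Z_{\ge1},\quad p\text{ a parent of }s. \tag{2}$$
If $a,b\in P$, then $|s|\le|a|+|b|$.

**The Markov tree** (see [A]). Define $m:P\to\mathbb N$ by $m(e_1)=1$, $m(e_2)=2$, $m(e_1+e_2)=5$, and
$$m(2u+v)=3m(u)m(u+v)-m(v)$$
for Farey pairs $u,v$. The map $\{u,v\}\mapsto\{m(u),m(v),m(u+v)\}$ is a bijection from Farey pairs onto the Markov triples other than $(1,1,1)$ and $(1,1,2)$. The three entries are distinct. The largest is $m(u+v)$, and it is the larger root of the Markov equation given the other two. No Markov number is divisible by $3$.

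It follows that $r(n)=\#m^{-1}(n)$, and that:

**(M)** If $u,v$ and $u',v'$ are Farey pairs with $m(u)=m(u')$ and $m(v)=m(v')$, then $u=u'$ and $v=v'$.

**The McShane–Rivin norm** [MR1, MR2]. There is a norm $\ell$ on $\mathbb R^2$ with
$$2\cosh(\ell(x)/2)=3m(x)\qquad(x\in P).$$
This is the length norm of the modular torus, combined with Cohn's correspondence [C] between simple geodesics and Markov numbers.

**Baker's theorem**, in the form of Baker and Wüstholz [BW]. Let $\gamma_1,\gamma_2,\gamma_3$ be positive numbers in a real field of degree at most $2$, with logarithmic heights at most $T$, where $T\geq1$. Let $b_1,b_2,b_3$ be integers with $|b_i|\le e^T$. Then $\sum b_i\log\gamma_i$ is either zero or at least $\exp(-CT^4)$ in absolute value, where $C$ is absolute.

**Conventions.** Throughout, $N$ is large and $\lambda=\log N$. The symbol $N^{O(1)}$ denotes a quantity between $N^{-C}$ and $N^{C}$, and $e^{O(h)}$ is used in the same way. The *height* of a reduced fraction $a/b$ is $\max(|a|,|b|)$. A *coincidence* is an element of
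$$S=\{(x;y)\in P_N\times P_N:\ x\ne y,\ \ell(x)=\ell(y)\}.$$
We shall prove that $\#S\ll\lambda^{28}$.

### Tangents and corners

Let $u,v$ be a Farey pair. Put $m=m(u)$ and $\mu=e^{\ell(u)/2}$, so that $\mu+\mu^{-1}=3m$. Then $\mu$ is a unit of norm $1$ in the real quadratic field $\mathbb Q(\mu)$. A bar denotes conjugation in this field. Define
$$\omega=m(u+v)-m(v)\mu^{-1},\qquad A=A(u,v)=\frac{3\omega}{\mu-\mu^{-1}} .$$
The recurrence and the Markov equation give
$$3m(v+ku)=A\mu^k+\bar A\mu^{-k}\ \ (k\ge0),\qquad \omega\bar\omega=-m^2,\qquad A\bar A=c(u):=\frac{9m^2}{9m^2-4}. \tag{3}$$
Because $m(u+v)$ is the larger root, $\omega+\bar\omega>0$, and so $A>\bar A>0$. Since $A+\bar A=3m(v)$, we get
$$A>3/2,\qquad 2\log A=\ell(v)+O(e^{-\ell(v)}). \tag{4}$$

By (3), the one-sided derivative of $\ell$ at $u$ in the direction $v$ is
$$\lim_{k\to\infty}\bigl(\ell(v+ku)-k\ell(u)\bigr)=2\log A.$$
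Let $\varphi_{u,v}$ be the corresponding tangent linear form, so that $\varphi_{u,v}(u)=\ell(u)$ and $\varphi_{u,v}(v)=2\log A$. It is unchanged when $v$ is replaced by $v+ku$.

By convexity and (4) for the pair $e_1,e_2$, both one-sided partial derivatives of $\ell$ exceed $1/2$ on the quadrant. Also $\ell(e_1),\ell(e_2)<4$. So for $x,y$ in the quadrant,
$$\tfrac12|y|\le\ell(x+y)-\ell(x)\le4|y|. \tag{5}$$

Define the *depth* of an interval by $\delta(a,b)=\ell(\operatorname{sh}(a,b))$. By (2) and (5), this is the minimum of $\ell$ on $P\cap(a,b)$, and for $T\ge1$,
$$\#\{z\in P\cap(a,b):\ell(z)\le\delta(a,b)+T\}\ll T^2. \tag{6}$$

Put $\kappa(z)=\log c(z)=4e^{-\ell(z)}\bigl(1+O(e^{-\ell(z)})\bigr)$. By (5), for $R\ge1$,
$$\sum_{z\in P,\ \ell(z)\ge R}\kappa(z)|z|\ll R^3e^{-R}. \tag{7}$$

The next lemma is an exact form of McShane and Rivin's description of the unit ball. The same weights appear in Hines's product identity [H]. We include a proof.

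**Lemma 1.** *There is a linear form $\ell_0$ such that, on the quadrant,*
$$\ell(x)=\ell_0(x)+\sum_{z\in P\setminus\{e_1,e_2\}}\kappa(z)\langle z,x\rangle .$$

*Proof.* On the segment $|w|=1$ of the quadrant, $\ell$ is convex and Lipschitz. Hence $\ell(x)=\ell_0(x)+\int\langle w,x\rangle\,d\nu(w)$ for a finite positive measure $\nu$ on the open segment. For a Farey pair $u,v$ and $x\in(u,v]$, this gives
$$\ell(x)-\varphi_{u,v}(x)=2\int_{(u,x)}\langle w,x\rangle\,d\nu(w). \tag{8}$$
For $w\in(u,v)$ with $|w|=1$, we have $\langle w,u\rangle+\langle w,v\rangle\ge1/\max(|u|,|v|)$. Apply (8) with $x=v$, and again with $u$ and $v$ exchanged. By (4),
$$\nu\bigl((u,v)\bigr)\ll\max(|u|,|v|)\bigl(e^{-\ell(u)}+e^{-\ell(v)}\bigr).$$
This is summable over Farey pairs with $1/2\le|u|/|v|\le2$. Every irrational direction lies in infinitely many such intervals, one for each turn of its Stern–Brocot path. By the Borel–Cantelli lemma, $\nu$ is carried by the rational directions.

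Let $z$ have parents $p,\tilde p$. Every term except $\langle z,\cdot\rangle$ is differentiable at $z$. So twice the coefficient of that term is
$$\varphi_{z,p}(p)+\varphi_{z,\tilde p}(\tilde p)-\ell(z).$$
The relation $m(z+p)=3m(z)m(p)-m(\tilde p)$ and its analogue for $\tilde p$ give $A(z,\tilde p)=e^{\ell(z)/2}\,\overline{A(z,p)}$. By (3), the coefficient is $\log c(z)$. ∎

**Lemma 2.**

(a) *If $\delta(a,b)\ge R\ge1$, there is a linear form $\varphi$ with bounded coefficients such that $|\ell(x)-\varphi(x)|\ll R^3e^{-R}|x|$ on $[a,b]$.*

(b) *Let $x=\alpha a+\beta b$ with $\alpha,\beta>0$, and write $z=z_aa+z_bb$. Then*
$$\alpha\ell(a)+\beta\ell(b)-\ell(x)=2\langle a,b\rangle\sum_{z\in P\cap(a,b)}\kappa(z)\min(\alpha z_b,\beta z_a)>0 .$$
*If $a,x,b\in P_N$, this quantity equals $N^{O(1)}e^{-\delta(a,b)}$.*

*Proof.* In Lemma 1, the terms with $z\notin(a,b)$ are linear on $[a,b]$. With (7), this gives (a). It also gives the identity in (b), because $\langle z,x\rangle=\langle a,b\rangle|\alpha z_b-\beta z_a|$. For the last claim, the term $z=\operatorname{sh}(a,b)$ gives the lower bound. The upper bound follows from (7), since $\delta(a,b)\le 8N$. ∎

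## 3. Coincidences approaching a pair of directions

A *fan* is a sequence $v_k=v_0+ku$, $k\ge0$, where $u,v_0$ is a Farey pair and $|v_0|\le|u|\le N$. Its *cells* are the intervals $[v_k,v_{k+1})$, and the *level* of this cell is $\ell(v_{k+1})$. For each Farey pair $u,v$ with $|u|\le N$, the interval $[v,v+u)$ is a cell of a fan. That fan is determined by $u$ and the side of $u$ on which $v$ lies.

**Proposition 3.** *For each $K\ge1$ there is a constant $C$ with the following property. Fix two fans. Consider the coincidences $(x;y)$ such that $x$ lies in a cell of the first fan, $y$ lies in a cell of the second, and the levels $R,R'$ of these cells satisfy $|R-R'|\le K\lambda$. Then only $O_K(\lambda^2)$ values $R\ge C\lambda^4$ occur.*

*Proof.* Primes refer to the second fan. Put $h=\lambda+\ell(u)+\ell(u')$. Implied constants may depend on $K$ but not on the fans. Before Step 3 they do not depend on $C$, which we take large.

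Let $x\in[v,v+u)$, and write
$$x=iv+j(v+u),\qquad i\ge1,\quad j\ge0,\quad \gcd(i,j)=1,\quad b:=i+j\le N .$$
Take $m,\mu,\omega,A$ as in (3). Put $F=\mathbb Q(\mu)$, $q=\mu^{-2}$ and $\varphi=\varphi_{u,v}$; these three depend only on the fan. Define
$$g=\frac{i+jq}{\omega^2}\in F .$$
By (3) and (4), $m^4g$ is an algebraic integer, and
$$g=e^{-R+O(h)},\qquad \bar g=e^{R+O(h)}. \tag{9}$$
The same estimates hold for $g'$.

By (8), $\ell(x)-\varphi(x)=2\sum_{z\in P\cap(x,u)}\kappa(z)\langle z,x\rangle$. The vectors $z=v+ku$ with $k\ge1$ contribute
$$8A^{-2}\bigl(1+O(A^{-2})\bigr)\sum_{k\ge1}q^k\bigl(ik+j(k-1)\bigr)=\tfrac89\,g\,\bigl(1+O(A^{-2})\bigr).$$
Every other $z$ has $\ell(z)\ge2\ell(v)\ge 2R-2h$, so (7) bounds the remaining terms. The same expansion holds for $y$. Since $\ell(x)=\ell(y)$,
$$\Phi:=\varphi(x)-\varphi'(y)=\tfrac89(g'-g)+O\bigl(e^{-2R+O(h)}\bigr). \tag{10}$$
Call $R$ *high* if $R\ge C\max(h,\lambda^4)$.

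**Step 1: if $R$ is high, then $g\ne g'$.**

Suppose $g=g'$. By (9), $g$ is irrational, so $F=F'$. Taking norms gives
$$\frac n{m^4}=\frac{n'}{m'^4},\qquad\text{where } n=(i-j)^2+9m^2ij=b^2+(9m^2-4)ij. \tag{11}$$
Write $m/m'=f/f'$ in lowest terms. Then $f^4\mid n$ and $f\mid m$, so $f\mid i-j$. Likewise $f'\mid i'-j'$.

We claim that $f,f'\le N$. This is clear if $i\ne j$ and $i'\ne j'$. If $i=j$ and $i'=j'$, all four numbers equal $1$, and (11) gives $m=m'$. By symmetry, the remaining case is $i=j=1$ and $i'\ne j'$. Then $n'm^2=9m'^4$. As $3\nmid m$, we have $n'\ne1$, so $j'\ge1$ and $n'>9m'^2$. Thus $m<m'$ and $f<f'\le N$. This proves the claim.

Next we show that
$$m=m'\qquad\text{and}\qquad\{i,j\}=\{i',j'\}. \tag{12}$$

*Case $\min(m,m')>N$.* The algebraic integer $f'\mu^{-1}-f\mu'^{-1}$ has trace $3(f'm-fm')=0$ and absolute value less than $1$. So its norm has absolute value less than $1$, and it is zero. Then $f/f'$ is a positive rational unit, so $m=m'$ and $n=n'$. Since $(i-j)^2$ and $(i'-j')^2$ are less than $9m^2$, we get $ij=i'j'$ and $|i-j|=|i'-j'|$. This gives (12).

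*Case $\min(m,m')\le N$.* Now $m,m'\le N^2$, so $h\ll\lambda$. Write $x=au+bv_0$ with $0\le a\le N$, and put $A_0=A(u,v_0)$. Then
$$\Phi/2=a\log\mu-a'\log\mu'+b\log A_0-b'\log A_0'.$$
Both $\mu$ and $\mu'$ are powers of the fundamental unit of $F$, with exponents $O(\lambda)$. That unit has logarithmic height $O(\lambda)$. So do $A_0$ and $A_0'$, because $|v_0|\le|u|\ll\lambda$ and likewise for the second fan. By (10), $|\Phi|\le e^{-2R+O(\lambda)}$. As $R\ge C\lambda^4$, Baker's theorem gives $\Phi=0$.

Exponentiating and taking norms gives $c(u)^b=c(u')^{b'}$. In lowest terms, the numerator and denominator of $c(u)$ differ by $1$ or $4$. Two positive $k$-th powers with $k\ge2$ never differ by $1$ or $4$. So neither $c(u)$ nor $c(u')$ is a perfect power in $\mathbb Q$. Hence $c(u)=c(u')$ and $b=b'$. Thus $m=m'$, and (11) gives $ij=i'j'$. Again (12) holds.

If $(i,j)=(i',j')$, then $g=g'$ gives $\omega=\omega'$, both being positive. Since $\mu$ is irrational, $m(v)=m(v')$ and $m(v+u)=m(v'+u')$. By (M), $x=y$, a contradiction.

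Otherwise $(i',j')=(j,i)$, with $i\ne j$ and $i,j\ge1$. Put $\theta=(i-j)/b$ and $t=(1-q)/(1+q)>1/2$. We have $\varphi(x)=2b\log A+2j\log\mu$ and $A^2/A'^2=(i+jq)/(j+iq)$. Therefore
$$\Phi=b\log\frac{i+jq}{j+iq}-2(i-j)\log\mu=2b\bigl(\operatorname{artanh}(\theta t)-\theta\operatorname{artanh}t\bigr).$$
All nonzero terms of the power series in $t$ have the same sign. So
$$|\Phi|\ge\tfrac23\, b\,|\theta|(1-\theta^2)t^3\gg1/N .$$
This contradicts (10), and Step 1 is proved.

**Step 2: no ten of these coincidences have high levels with $R_{k+1}\ge R_k+Ch$ for $1\le k\le 9$ and $R_{10}\le\frac65R_1$.**

Suppose there are ten. The first five vectors $(x_k;y_k)\in\mathbb Z^4$ satisfy a nontrivial linear relation with integer coefficients $d_k=O(N^4)$. So do the last five. Put
$$G_1=\sum_{k=1}^5d_kg_k,\qquad G_2=\sum_{k=6}^{10}d_kg_k,$$
and define $G_1',G_2'$ in the same way from the $g_k'$.

By (9) and the spacing of the levels, each sum is dominated by its first nonzero term, and its conjugate by the last. So all four sums are nonzero, and
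$$|G_2/G_1|<1<|\bar G_2/\bar G_1|. \tag{13}$$
Since $\Phi$ is linear in $(x;y)$, (10) gives $|G_1-G_1'|,\ |G_2-G_2'|\le e^{-2R_1+O(h)}$. Note also that $mm'=e^{O(h)}$.

Suppose $F\ne F'$. Let $\Theta=G_1G_2'-G_2G_1'$, an element of the quartic field $FF'$. Then $|\Theta|\le e^{-3R_1+O(h)}$. Two of its other conjugates are at most $e^{R_{10}-R_1+O(h)}$ in absolute value, and the last is at most $e^{2R_{10}+O(h)}$. So the norm of the algebraic integer $(mm')^4\Theta$ has absolute value at most
$$e^{4R_{10}-5R_1+O(h)}\le e^{-R_1/5+O(h)}<1 .$$
Hence $\Theta=0$, and $G_2/G_1=G_2'/G_1'\in F\cap F'=\mathbb Q$. This contradicts (13).

Suppose $F=F'$. The norm of the algebraic integer $(mm')^4(G_1-G_1')$ has absolute value at most $e^{R_{10}-2R_1+O(h)}<1$. So $\sum_{k\le5}d_k(g_k-g_k')=0$. By Step 1, each $(mm')^4(g_k-g_k')$ is a nonzero algebraic integer. Its norm is at least $1$ in absolute value, so (9) gives $|g_k-g_k'|=e^{-R_k+O(h)}$. The first nonzero term of the sum therefore dominates the others, a contradiction.

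**Step 3: counting.**

Any real interval of length $h$ contains $O(\lambda)$ of the values $R$ that occur. Indeed, by (5) the levels of the first fan are spaced at least $|u|/2\ge\max(1/2,\ell(u)/8)$ apart, and similarly for the second. This proves the claim if the largest summand of $h$ is $\lambda$ or $\ell(u)$. If it is $\ell(u')$, there are $O(1)$ possible values of $R'$, and each allows $O(\lambda)$ values of $R$.

In particular, $O(\lambda)$ values are below $Ch$. All values lie in $[1,8N]$, which is covered by $O(\lambda)$ intervals $[T,\frac65T]$. By Step 2, the high values in each of these lie in nine intervals of length $Ch$. The total is $O(\lambda^2)$. ∎

**Proposition 4.** *Fix $K\ge1$ and $\xi,\eta\in P_N$. Consider the coincidences $(x;y)$ with $x\ne\xi$, $y\ne\eta$ and*
$$|\delta(x,\xi)-\delta(y,\eta)|\le K\lambda .$$
*On this set, $\operatorname{sh}(x,\xi)$ takes $O_K(\lambda^4)$ values.*

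*Proof.* We may fix the side of $\xi$ on which $x$ lies, and the side of $\eta$ on which $y$ lies. Write $\operatorname{sh}(x,\xi)=v+u$, where $v$ is the parent on the side of $x$. Then $x\in[v,v+u)$ and $\xi\in(v+u,u]$. Thus $|u|\le N$, and $x$ lies in a cell of level $\delta(x,\xi)$.

The Farey intervals $[v,u]$ that arise contain a one-sided neighbourhood of $\xi$, all on the same side. So they are nested. If $[\tilde v,\tilde u]$ is strictly inside $[v,u]$, it lies in $[v+u,u]$. Then either $\tilde u=u$ or $|\tilde u|\ge2|u|$. Hence only $O(\lambda)$ fans occur for $x$, and likewise for $y$.

Apply Proposition 3 to the $O(\lambda^2)$ pairs of fans. It gives $O_K(\lambda^4)$ vectors $v+u$ with $\ell(v+u)\ge C\lambda^4$. By nesting, distinct vectors $v+u$ have distinct sizes $|v+u|$. So only $O_K(\lambda^4)$ of them have $\ell(v+u)<C\lambda^4$. ∎

## 4. The coincidences lie in few planes

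**Proposition 5.** *The set $S$ is contained in a union of $O(\lambda^{10})$ two-dimensional subspaces of $\mathbb R^4$.*

*Proof.* Cut the quadrant at all $z\in P$ with $\ell(z)<10\lambda$. This gives $O(\lambda^2)$ closed intervals of depth at least $10\lambda$. Fix two of them, $I$ and $J$. It suffices to cover the coincidences in $I\times J$ by $O(\lambda^6)$ planes.

**A hyperplane.** Let $\varphi,\psi$ be the linear forms given by Lemma 2(a) on $I,J$. Put $\Phi(x;y)=\varphi(x)-\psi(y)$. Then $\Phi=O(N^{-8})$ on the coincidences in $I\times J$.

We may assume that three of these coincidences, $w_1,w_2,w_3$, are linearly independent. Put $\Pi(w)=\det(w_1,w_2,w_3,w)$. This is a nonzero integral linear form with coefficients $O(N^3)$.

By (5), $\varphi(x)\gg|x|$ on $I$ and $\psi(y)\gg|y|$ on $J$. Choose a bounded vector $w_0$ with $\Phi(w_0)=1$. For any $w$, the four vectors $w_k-\Phi(w_k)w_0$ ($k=1,2,3$) and $w-\Phi(w)w_0$ lie in $\ker\Phi$. Expanding their vanishing determinant gives
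$$\Pi(w)=\Pi(w_0)\Phi(w)+O(N^{-6}|w|).$$
For a coincidence $w$ in $I\times J$, the integer $\Pi(w)$ is therefore $O(N^{-5})$, and so it is zero.

The formula also shows that $|\Pi(w_0)|\gg1$. Changing the sign of $\Pi$ if necessary, assume $\Pi(w_0)>0$. Write $\Pi(x;y)=\pi(x)-\pi'(y)$. The formula then shows that $\pi>0$ on $I$ and $\pi'>0$ on $J$, away from the origin.

**Two convex functions.** Choose coordinate functions $\chi,\chi'$ on $\mathbb R^2$ that are not proportional to $\pi,\pi'$ respectively. Put $U=\chi(x)/\pi(x)$ and $V=\chi'(y)/\pi'(y)$, and define
$$f(U)=\ell(x)/\pi(x),\qquad g(V)=\ell(y)/\pi'(y).$$
By Lemma 2(b), $f$ and $g$ are strictly convex. Coincidences satisfy $f(U)=g(V)$.

Cut $I$ and $J$ at the minima of $f$ and $g$, and treat each of the at most four products separately. After changing the signs of $\chi,\chi'$ if necessary, both functions are strictly increasing. The coincidences can then be listed as $(x_0;y_0),\dots,(x_n;y_n)$, with $U_i$ and $V_i$ both strictly increasing. The $U_i$ and $V_i$ are rationals of height $N^{O(1)}$. Define
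$$\sigma_i=\frac{f(U_i)-f(U_{i-1})}{U_i-U_{i-1}},\qquad \tau_i=\frac{g(V_i)-g(V_{i-1})}{V_i-V_{i-1}},\qquad \rho_i=\frac{\sigma_i}{\tau_i}=\frac{V_i-V_{i-1}}{U_i-U_{i-1}} .$$
The sequences $\sigma_i$ and $\tau_i$ are positive and increasing. Each $\rho_i$ is a positive rational of height at most $N^{C_1}$, for an absolute constant $C_1$.

For $i<j$ we have
$$\sigma_j-\sigma_i=N^{O(1)}e^{-\delta(x_{i-1},x_j)},\qquad \tau_j-\tau_i=N^{O(1)}e^{-\delta(y_{i-1},y_j)}. \tag{14}$$
For $j=i+1$ this is Lemma 2(b). The general case follows by summing $O(N^2)$ consecutive differences, since the intervals $(x_{k-1},x_{k+1})$ with $i\le k<j$ have union $(x_{i-1},x_j)$.

If $\sigma_i\ge2N^{2C_1}\sigma_1$, then also $\tau_i\ge2\tau_1$. In that case (14) shows that $\delta(x_0,x_i)$ and $\delta(y_0,y_i)$ both equal $-\log\sigma_i+O(\lambda)$. Apply Proposition 4 with $\xi=x_0$ and $\eta=y_0$. For the remaining indices, $\log\sigma_i=\log\sigma_1+O(\lambda)$. So all the numbers $-\log\sigma_i$ are covered by $O(\lambda^4)$ real intervals of the form $[R,R+\lambda]$.

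**Few changes of slope.** Call $i<n$ a *break* if $\rho_{i+1}\ne\rho_i$. At a break, $\rho_{i+1}/\rho_i$ or its inverse is at least $1+N^{-2C_1}$. Hence so is one of $\sigma_{i+1}/\sigma_i$ and $\tau_{i+1}/\tau_i$. By (14),
$$\min\bigl(\delta(x_{i-1},x_{i+1}),\ \delta(y_{i-1},y_{i+1})\bigr)\le-\log\sigma_i+O(\lambda). \tag{15}$$

Let $i_0\le i\le i_1$ be the indices with $-\log\sigma_i\in[R,R+\lambda]$, and suppose $i_0<i_1$. By (14), the intervals $(x_{i_0-1},x_{i_1})$ and $(y_{i_0-1},y_{i_1})$ have depth at least $R-O(\lambda)$. By (6), each contains $O(\lambda^2)$ vectors $z\in P$ with $\ell(z)\le R+O(\lambda)$. A vector lies in at most two of the intervals $(x_{i-1},x_{i+1})$, and in at most two of the intervals $(y_{i-1},y_{i+1})$. By (15), this range of indices contains $O(\lambda^2)$ breaks.

So there are $O(\lambda^6)$ breaks in all. Between successive breaks, the points with coordinates $U_i,V_i$ are collinear. Since $\pi(x),\chi(x),\chi'(y)$ are linear coordinates on $\ker\Pi$, the corresponding coincidences lie in a two-dimensional subspace. ∎

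## 5. Each plane contains few coincidences

**Proposition 6.** *A two-dimensional subspace of $\mathbb R^4$ contains $O(\lambda^{18})$ coincidences.*

*Proof.* We may assume that the plane contains three coincidences. It then projects isomorphically onto each factor $\mathbb R^2$. Otherwise the three would share one component, and their other components would be three collinear vectors of equal norm, contrary to Lemma 2(b).

So the plane is the graph of a matrix $M\in GL_2(\mathbb Q)$, different from the identity, whose entries have height $N^{O(1)}$. Put $\Delta=|\det M|$ and
$$Z=\{x:(x;Mx)\in S\}.$$
Order $Z$ and $MZ$ by direction. The map $M$ preserves or reverses this order. Lemma 2(b) gives:

**(D)** Suppose $x\in(a,b)$, the vectors $a,x,b$ and their images under $M$ lie in $P_N$, and $\ell=\ell\circ M$ at $a,x,b$. Then $\delta(a,b)=\delta(Ma,Mb)+O(\lambda)$.

This applies to any two non-consecutive points $a,b$ of $Z$. So Proposition 4 gives:

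**(E)** For each $\xi\in Z$, there are $O(\lambda^4)$ vectors $\operatorname{sh}(x,\xi)$ with $x\in Z\setminus\{\xi\}$. By symmetry, the same holds for $MZ$.

**Step 1: reduction to deep intervals.**

Let $H=C_2\lambda^4$, where $C_2$ is a large absolute constant. Call a Farey interval *deep* if both endpoints have size $|\cdot|$ at least $H$.

There are $O(H^2)$ vectors $z\in P$ with $|z|<H$. Two consecutive ones form a Farey pair $u,v$ with $|u+v|\ge H$. A vector of $P$ between them is $\alpha u+\beta v$, where we may assume $\alpha\ge\beta\ge1$ by exchanging $u$ and $v$. It lies in $[v+ku,v+(k+1)u)$ for some $k\ge1$, and this interval is deep.

For fixed $u,v$, only $O(\lambda^4)$ of these intervals meet $Z$. To see this, take $\xi\in Z$ in the one with the largest index $k_0$. A point $x\in Z$ in the interval of index $k\le k_0-2$ has $\operatorname{sh}(x,\xi)=v+(k+1)u$, so (E) applies.

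Thus $Z$ splits into $O(H^2\lambda^4)=O(\lambda^{12})$ blocks of consecutive points, each of which is a single point or lies in a deep interval. The same holds for $MZ$. Since $M$ is monotone, the common refinement of the two partitions also has $O(\lambda^{12})$ blocks.

It remains to prove that $\#Z_0\ll\lambda^6$ for a block $Z_0$ with at least two points. Here $Z_0\subset I$ and $MZ_0\subset J$, with $I$ and $J$ deep. From now on, implied constants do not depend on $C_2$.

Write $t\approx t'$ if $|t-t'|\le N^{O(1)}e^{-H/2}$. Two positive rationals of height $N^{O(1)}$ whose logarithms are related by $\approx$ are equal.

Both $I$ and $J$ have depth at least $H$. By Lemma 2(a), there are linear forms $\varphi,\psi$ such that, for vectors of size $N^{O(1)}$,
$$\ell\approx\varphi\ \text{ on } I,\qquad \ell\approx\psi\ \text{ on } J,\qquad \varphi\approx\psi\circ M\ \text{ on }\mathbb R^2. \tag{16}$$
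The third relation holds at two points of $Z_0$, and follows in general by linearity.

Let $(a,b)$ be a subinterval of $I$ or $J$, and let $s=\operatorname{sh}(a,b)$. The parents of $s$ lie in the same deep interval, so they have size at least $H$. By (2) and (5),
$$\ell(s)\ge H,\qquad \ell(z)\ge\ell(s)+H/2\quad\text{for all other }z\in P\cap(a,b). \tag{17}$$

**Step 2: a tree.**

A *node* will be a set $W$ of at least two consecutive points of $Z_0$. The root is $Z_0$. For a node $W$ with extreme points $a,b$, put $s_W=\operatorname{sh}(a,b)$. Divide $W\setminus\{s_W\}$ into the parts on the two sides of $s_W$. Each part with at least two points is a child of $W$. Distinct nodes have distinct vectors $s_W$. Call $W$ a *fork* if it has two children.

Let $\xi$ belong to a terminal node. For every proper ancestor $W$ of that node, $s_W=\operatorname{sh}(x,\xi)$ for one of the extreme points $x$ of $W$. By (E), the tree has depth $O(\lambda^4)$.

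The number of terminal nodes is one more than the number of forks. Each node has at most three points that belong to none of its children. So it suffices to show that there are $O(\lambda^2)$ forks.

Assume there are at least two forks. The last common ancestor $W_1$ of all the forks is itself a fork. Let $W_2$ be another fork, and put $s_k=s_{W_k}$. By (2) and (17),
$$s_2=\alpha s_1+\beta p_1,\qquad \ell(s_2)\ge\ell(s_1)+H/2, \tag{18}$$
where $\alpha,\beta\ge1$ are integers and $p_1$ is a parent of $s_1$, with $|p_1|\ge H$.

**Step 3: corners cancel at a fork.**

Let $W$ be any fork, with extreme points $a,b$. Write
$$s=\operatorname{sh}(a,b)=s_aa+s_bb,\qquad s'=\operatorname{sh}(Ma,Mb)=s_a'Ma+s_b'Mb .$$
Put $r=s_a/s_a'$, $t_0=s_b/s_a$ and $t_0'=s_b'/s_a'$. These are positive rationals of height $N^{O(1)}$. Both $s$ and $s'$ lie in $P_N$, because the two open intervals contain points of $P_N$.

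Let $x\in W\cap(a,b)$ be proportional to $a+tb$. The left side of the identity in Lemma 2(b) has the same value for $a,x,b$ as for $Ma,Mx,Mb$. By (7) and (17), the two sums are dominated by the terms $s$ and $s'$, with relative error at most $N^{O(1)}e^{-H/2}$. Therefore
$$\ell(s)-\ell(s')\approx\log\left(\frac r\Delta\cdot\frac{\min(t,t_0)}{\min(t,t_0')}\right). \tag{19}$$
So the rational number $\min(t,t_0)/\min(t,t_0')$ is the same for all such $x$.

As a function of $t$, this ratio is monotone, and it is strictly monotone between $t_0$ and $t_0'$. Since $W$ is a fork, values $t<t_0$ and $t>t_0$ both occur. Hence $t_0=t_0'$, which means that
$$Ms=rs'.$$
Now apply Lemma 2(b) to $a,s,b$ and to $Ma,s',Mb$. Since $\ell(s')=\ell(s)+O(\lambda)$ by (19), we get
$$|\ell(s)-r\ell(s')|\le N^{O(1)}e^{-\ell(s)}. \tag{20}$$
Together with (19), this gives
$$(1-1/r)\,\ell(s)\approx\log(r/\Delta). \tag{21}$$

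**Step 4: the case $\Delta\ne1$.**

For each fork put $\gamma=r/\Delta$ and $\hat s=(1-1/r)s$. By (21), $r=1$ if and only if $\gamma=1$. As $\Delta\neq1$, neither equals $1$. So $\hat s\ne0$, and different forks have non-parallel vectors $\hat s$. By (16) and (21), $\varphi(\hat s)\approx\log\gamma$.

Subscripts $1,2$ refer to $W_1,W_2$. For any fork, write $\hat s=c_1\hat s_1+c_2\hat s_2$, with $c_1,c_2$ rational of height $N^{O(1)}$. Then $\log\gamma\approx c_1\log\gamma_1+c_2\log\gamma_2$. Clear denominators and apply Baker's theorem with $T=O(\lambda)$. If $C_2$ is large enough, it gives the exact relation
$$\log\gamma=c_1\log\gamma_1+c_2\log\gamma_2 .$$

Suppose $\gamma_1,\gamma_2$ are multiplicatively independent. Then there are two primes at which their valuations form a nonsingular $2\times2$ matrix. The valuations of $\gamma$ at these primes determine $c_1$ and $c_2$, and hence the fork. These valuations are $O(\lambda)$, so there are $O(\lambda^2)$ forks, as required.

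Suppose instead that $\gamma_k=\gamma_0^{n_k}$ for $k=1,2$, with $\gamma_0>1$ rational. Then $0<|n_k|\ll\lambda$. By (17) and (21), $|1-1/r_k|\ll|\log\gamma_k|/H$, which is small. Hence
$$|n_1-n_2|\log\gamma_0=|\log r_1-\log r_2|\ll\frac{\lambda}{H}\log\gamma_0 .$$
So $n_1=n_2$ and $r_1=r_2\ne1$. Now (21) gives $\ell(s_1)\approx\ell(s_2)$, contrary to (18).

**Step 5: the case $\Delta=1$.**

We show that two forks cannot exist. Consider any fork. We have $|\log r|\le(1+|\log r|)\,|1-1/r|$. So if $r\ne1$, then (21) gives $\ell(s)\ll\lambda$, contrary to (17). Thus $r=1$ and $Ms=s'$. By (20),
$$|m(s)-m(s')|\le N^{O(1)}e^{-\ell(s)/2}<1 .$$
So $m(s)=m(s')$ and $\ell(s)=\ell(s')$.

Let $p$ be the parent of $s$ on the side of $a$, and let $p'$ be the parent of $s'$ on the side of $Ma$. Since $\Delta=1$, we have $\det(Mp,s')=\det(p',s')$. Therefore
$$Mp=p'+\theta s'\qquad\text{for some }\theta\in\mathbb Q .$$
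The pairs $s,p$ and $s',p'$ are bases of $\mathbb Z^2$. So the denominator $d$ of $\theta$ is the least positive integer for which $dM$ is integral. In particular, $d$ does not depend on the fork.

*Suppose $d=1$.* By (16), $\ell(p)\approx\ell(p')+\theta\ell(s)$. Both $\ell(p)$ and $\ell(p')$ lie in $[H/2,\ell(s)]$, so the integer $\theta$ is zero. Write $a=is+jp$ with $i\ge0$ and $j\ge1$. Then $Ma=is'+jp'$.

The intervals $(p,s)$ and $(p',s')$ have depth greater than $\ell(s)$. So Lemma 2(b) and the equality $\ell(a)=\ell(Ma)$ give
$$|\ell(p)-\ell(p')|\le N^{O(1)}e^{-\ell(s)}.$$
(If $i=0$, this is immediate.) As above, it follows that $m(p)=m(p')$. By (M), $s=s'$ and $p=p'$. Then $M$ is the identity, a contradiction.

*Suppose $d>1$.* Since $W$ is a fork, $(a,s)$ contains a point of $Z$. So (D) gives $\delta(a,s)=\delta(Ma,s')+O(\lambda)$.

As $a\in[p,s)$, we have $\operatorname{sh}(a,s)=p+ks$ for an integer $k\geq1$. Likewise $\operatorname{sh}(Ma,s')=p'+k's'$. Both vectors have size at most $2N$. By (16),
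$$\delta(a,s)-\delta(Ma,s')\approx(\theta+k-k')\,\ell(s).$$
Since $|\theta+k-k'|\ge1/d$, every fork satisfies $\ell(s)\ll d\lambda$.

On the other hand, $Ms_1$ and $Ms_2$ are integral. By (18), $\beta Mp_1$ is integral too. As $s_1,p_1$ is a basis of $\mathbb Z^2$, the matrix $\beta M$ is integral, and so $\beta\geq d$. Then (5) gives $\ell(s_2)\ge dH/2$. This contradicts $\ell(s_2)\ll d\lambda$.

In all cases there are $O(\lambda^2)$ forks. Hence $\#Z_0\ll\lambda^6$ and $\#Z\ll\lambda^{18}$. ∎

## 6. Proof of the Theorem

Propositions 5 and 6 give $\#S\ll(\log N)^{28}$. If $m(x)\le X$, then $\ell(x)\le2\log3X$, and so $|x|\le4\log3X$ by (5). The sum $\sum_{n\le X}r(n)(r(n)-1)$ counts the ordered pairs $x\ne y$ in $P$ with $m(x)=m(y)\le X$. All these pairs lie in $S$ when $N=\lceil4\log3X\rceil$. This proves the Theorem for large $X$, and the remaining range is absorbed in the constant. ∎

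## References

[A] M. Aigner, *Markov's Theorem and 100 Years of the Uniqueness Conjecture*, Springer, 2013.

[Ba] A. Baragar, On the unicity conjecture for Markoff numbers, *Canad. Math. Bull.* 39 (1996), 3–9.

[BP] E. Bombieri and J. Pila, The number of integral points on arcs and ovals, *Duke Math. J.* 59 (1989), 337–357.

[Bu] J. O. Button, The uniqueness of the prime Markoff numbers, *J. London Math. Soc.* (2) 58 (1998), 9–17.

[BW] A. Baker and G. Wüstholz, Logarithmic forms and group varieties, *J. Reine Angew. Math.* 442 (1993), 19–62.

[C] H. Cohn, Representation of Markoff's binary quadratic forms by geodesics on a perforated torus, *Acta Arith.* 18 (1971), 125–136.

[DLN] Doan, Li and Nguyen, McShane–Rivin norm balls and simple-length multiplicities, preprint, 2026.

[F] G. Frobenius, Über die Markoffschen Zahlen, *Sitzungsber. Preuss. Akad. Wiss.* (1913), 458–487.

[GMS] J. Gaster, D. Martínez-Granado and C.-L. Simon, Large simple length multiplicity on $X(n)$, arXiv:2611.16078.

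[H] R. Hines, An infinite product on the Teichmüller space of the once-punctured torus, arXiv:2001.05557.

[MR1] G. McShane and I. Rivin, Simple curves on hyperbolic tori, arXiv:math/0005220.

[MR2] G. McShane and I. Rivin, A norm on homology of surfaces and counting simple geodesics, arXiv:math/0005222.

[R] M. S. Risager, Counting Markov triples and simple geodesics, arXiv:2610.36069.

[S] P. Schmutz, Systoles of arithmetic surfaces and the Markoff spectrum, *Math. Ann.* 305 (1996), 191–203.

[TZ] H. Tan and Y. Zhang, A computational verification of the Markov uniqueness conjecture for $z\le10^{500000}$, arXiv:2611.01007.

[Za] D. Zagier, On the number of Markoff numbers below a given bound, *Math. Comp.* 39 (1982), 709–723.

[Zh] Y. Zhang, An elementary proof of uniqueness of Markoff numbers which are prime powers, arXiv:math/0606283.
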